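# The optimal constant in the lower bound for nodal length on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nodal set of a Laplace eigenfunction with eigenvalue $\lambda$ on a closed surface $M$ has length at least $\frac1\pi\operatorname{Area}(M)\sqrt\lambda-O(\lambda^{-1/2})$. The constant $1/\pi$ is optimal; the best previous constant was $1/11$. The bound has a local version and refines to an exact identity. On the round sphere, the least nodal length in degree $n$ is $4n+2+(\frac12+o(1))\frac{\log n}{n}$. This confirms, to three terms, Gichev's suggestion that zonal harmonics are the minimizers.

## 1. Introduction

Throughout, $u\not\equiv0$ is a real solution of $\Delta u+k^2u=0$, $k>0$, on a smooth connected Riemannian surface. Its nodal set is $Z=\{u=0\}$, and $L(u)=\mathcal H^1(Z)$. We write $K=K_+-K_-$ for the Gauss curvature and $|\cdot|$ for area or boundary length.

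### Previous results

On a closed surface $M$, Yau's conjecture $ck\le L(u)\le Ck$ is now known. The lower bound is due to Brüning [3] and Yau. The upper bound is due to Donnelly–Fefferman [8] for analytic metrics and to the recent preprint [13] for smooth metrics. The optimal constant in the lower bound has remained open. The best results I know are the following, where $j_1=2.404\ldots$ is the first zero of $J_0$.

* **Closed surfaces.** Savo [15] proved $L(u)\ge\frac1{11}k|M|$ for large $k$, and for all $k$ if $K\ge0$.
* **Planar domains.** For Dirichlet eigenfunctions, Brüning and Gromes [4] obtained the leading term $k|\Omega|/(2j_1)\approx0.208\,k|\Omega|$. Bérard and Helffer [1] refined the lower-order terms and extended both methods to spectral partitions.
* **The sphere.** Gichev [10] proved $L(u)>\frac{2\pi}{j_1}(n+\frac12)\approx2.61\,n$ in degree $n$. He suggested that the zonal harmonic, whose nodal length is asymptotic to $4n$, gives the sharp bound.
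* **Separable examples.** Han, Murray and Tran [11] studied the constant $\liminf L(u)/k$. For the disc and irrational rectangles it equals $\operatorname{Area}/\pi\approx0.318\operatorname{Area}$.

### New results

Put
$$\gamma=\frac{\pi^2}8-\frac12,\qquad \beta(D)=\int_DK_+-2\pi\chi(D).$$

**Theorem 1.** *Let $U$ be a compact connected surface with $m\ge0$ smooth boundary circles. Let $u$ be a solution in the interior of $U$, with no boundary condition. Then*
$$L(u)+\frac12|\partial U|\ \ge\ \frac k\pi|U|-\frac{\gamma}{\pi k}\bigl(\beta(U)+2\pi m\bigr).$$
*In particular, every nonconstant eigenfunction on a closed surface $M$ satisfies*
$$L(u)\ \ge\ \frac k\pi|M|-\frac\gamma{\pi k}\int_MK_-.\tag{1}$$

Plane waves on a flat torus give equality in (1), so $1/\pi$ is the optimal universal constant. For a Euclidean disc of radius $R$, the theorem gives $L(u)\ge kR^2-\pi R$. Applying it to disjoint discs that nearly fill an open set $O\subset M$ gives
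$$\liminf_{k\to\infty}k^{-1}\mathcal H^1(Z\cap O)\ge |O|/\pi$$
for every sequence of eigenfunctions.

The deficit in (1) can be computed exactly. Define an amplitude $\rho\ge0$ and a phase $\theta\in[0,\pi/2]$ by
$$k|u|=\rho\cos\theta,\qquad|\nabla u|=\rho\sin\theta.$$
Let $S=\{\rho=0\}$ be the singular set, and put
$$G(\theta)=\frac{\theta^2-\sin^2\theta}2\in[0,\gamma],\qquad w(\theta)=\frac{(\theta-\sin\theta\cos\theta)\cos\theta}{\sin^3\theta}\ge0,$$
$$E(u)=\int_Mw(\theta)\,|\nabla\log\rho|^2 .$$
Here $w(0)=2/3$, and $w$ is comparable to $\cos\theta$.

**Theorem 2.** *On a closed surface,*
$$\pi k\,L(u)=k^2|M|+E(u)+\int_MG(\theta)K+2\pi\gamma\sum_{x\in S}(\operatorname{ord}_xu-1).\tag{2}$$
*If $K\ge0$, then $L(u)=k|M|/\pi$ if and only if $M$ is flat and $u$ lifts to a plane wave $a\cos(\xi\cdot x+b)$ on $\mathbb R^2$.*

**Theorem 3.** *Consider spherical harmonics of degree $n\ge1$ on the unit sphere $S^2$.*

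*(a) Every such harmonic satisfies $L(u)>4n+2$.*

*(b) The infimum of $L(u)$ in degree $n$ and the nodal length of the zonal harmonic both equal*
$$4n+2+\Bigl(\frac12+o(1)\Bigr)\frac{\log n}n .$$

*(c) If $L(u_n)\le4n+2+O(n^{-1}\log n)$, then $\|u_n\|_\infty\ge n^{1/2-o(1)}\|u_n\|_2$.*

I do not prove that the zonal harmonic is the exact minimizer for each fixed $n$.

### Method

Tilli and Zucco [17] showed that combs asymptotically maximize the first eigenvalue among connected Dirichlet regions of given length. They compose the one-dimensional ground state with the distance function, and integrate by parts against a quadratic bound for the area of tubes. Test functions of this kind go back to Makai and Pólya [14].

We regard the nodal set as the Dirichlet region. The obstacle is that the error term in [17] counts connected components. A nodal set can have of order $k^2$ components, which changes the leading constant. Savo's argument loses in a similar way, through a term $\max(\beta(D),0)$ for each nodal domain $D$.

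We prove a bound that is *linear* in $\beta(D)$ and still has the sharp leading term. The errors then cancel by Euler's formula, as they do in the inradius argument of [4]. Replacing the distance by the phase $\theta$ turns the inequality into the identity (2).

## 2. Preliminaries

**Nodal structure** (Bers [2], Cheng [6]). The set $S$ is discrete. At a zero of order $\ell$, in normal coordinates, $u$ is a nonzero homogeneous harmonic polynomial of degree $\ell$ plus a smooth $O(r^{\ell+1})$ remainder. Near that point, $Z$ consists of $2\ell$ arcs of class $C^1$ meeting at equal angles.

**The Fiala–Hartman inequality** ([9], [12]; see also [15, Appendix 1] and [5, Chapter 1]). Let $D$ be a compact connected surface with nonempty smooth boundary. Put $d=\operatorname{dist}(\cdot,\partial D)$, $R=\max d$ and $V(t)=|\{d<t\}|$. Then $V$ is Lipschitz, and for almost every $t\in(0,R)$,
$$V'(t)\le|\partial D|+\int_0^t\Bigl(\int_{\{d>r\}}K-2\pi\chi(D)\Bigr)dr.\tag{3}$$

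**Dong's inequality** [7]. Off $S$, the function $q=|\nabla u|^2+k^2u^2/2$ satisfies
$$\Delta\log q\ge-k^2-2K_-.\tag{4}$$
Indeed, let $A$ be the trace-free Hessian of $u$. Then $\nabla q=2A\nabla u$, so $|\nabla q|^2\le2|A|^2q$. Bochner's formula gives $\Delta q=2|A|^2+(2K-k^2)|\nabla u|^2$, and (4) follows.

## 3. The distance test function

Let $D$ be as in (3), with first Dirichlet eigenvalue $\lambda_1(D)$. Put $t_0=\pi/(2k)$.

**Lemma 4.** *Suppose $\lambda_1(D)\ge k^2$. Let $H\in C^1[0,t_0]$ be nondecreasing, with $H(0)=0$ and $V\le H$ on $[0,\min(R,t_0)]$. Then*
$$|D|\le2\int_0^{t_0}\cos^2(kt)\,H'(t)\,dt.$$

*Proof.* Since $V$ is constant after $R$, we have $V\le H$ on all of $[0,t_0]$. The function $\varphi=\sin(k\min(d,t_0))$ vanishes on $\partial D$, and almost everywhere
$$|\nabla\varphi|^2-k^2\varphi^2=k^2\bigl(2\cos^2(kd)\mathbf 1_{\{d<t_0\}}-1\bigr).$$
The integral of the left side is nonnegative. Hence
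$$|D|\le2\int_0^{t_0}\cos^2(kt)V'(t)\,dt=2k\int_0^{t_0}\sin(2kt)V(t)\,dt.$$
Replace $V$ by $H$ and integrate by parts again. ∎

**Proposition 5.** *If $\lambda_1(D)=k^2$, then*
$$k^2|D|\le\frac\pi2k|\partial D|+\gamma\beta(D).\tag{5}$$
*If only $\lambda_1(D)\ge k^2$, the same holds with $\max(\beta(D),0)$ in place of $\beta(D)$.*

*Proof.* Write $\beta=\beta(D)$. By (3), $V(t)\le H(t):=|\partial D|t+\beta t^2/2$ on $[0,R]$. Also
$$2\int_0^{t_0}\cos^2(kt)\,dt=\frac\pi{2k},\qquad2\int_0^{t_0}t\cos^2(kt)\,dt=\frac\gamma{k^2}.$$
Lemma 4, with $\max(\beta,0)$ in place of $\beta$ in $H$, gives the second assertion. It remains to show that $H$ itself is nondecreasing on $[0,t_0]$ when $\beta<0$ and $\lambda_1(D)=k^2$.

Integrate (4) for the ground state of $D$. On $\partial D$, the outward derivative of $\log q$ is $-2\kappa_g$, where $\kappa_g$ is the geodesic curvature. Gauss–Bonnet then gives $k^2|D|\ge2|\beta|$, as in [15, Lemma 11]. On the other hand, $|D|\le H(R)\le|\partial D|^2/(2|\beta|)$. Therefore
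$$k|\partial D|\ge2|\beta|.\tag{6}$$
Since $2>\pi/2$, we get $H'\ge0$ on $[0,t_0]$. ∎

### Proof of Theorem 1

If $m>0$, replace $U$ by $\{\operatorname{dist}(\cdot,\partial U)\ge\varepsilon\}$ and let $\varepsilon\to0$ at the end. By Sard's theorem, we may thus assume that $u$ is smooth up to $\partial U$ and that $Z$ meets $\partial U$ transversally, outside $S$. Then $\Gamma=Z\cup\partial U$ is a nonempty finite graph, all of whose vertices have degree at least two.

Call the components $D$ of $U\setminus\Gamma$ *faces*. Their perimeters sum to $2L(u)+|\partial U|$. By rounding corners, each face is exhausted by smooth subdomains with the same Euler characteristic, whose areas, perimeters and first eigenvalues converge to those of the face. So Proposition 5 applies to faces.

If $\overline D$ misses $\partial U$, then $\lambda_1(D)=k^2$, and we use (5). Otherwise $\lambda_1(D)\ge k^2$, because $|u|$ is a positive solution in $D$. In that case we use the second assertion of Proposition 5 and
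$$\max(\beta(D),0)\le\int_DK_+-2\pi\min(\chi(D),0).$$

Let $Y$ be the union of $\Gamma$ with those faces that are discs and whose closures meet $\partial U$. By additivity, $\sum_{D\not\subset Y}\chi(D)=\chi(U)-\chi(Y)$. Summing over all faces gives
$$k^2|U|\le\frac\pi2k\bigl(2L(u)+|\partial U|\bigr)+\gamma\bigl(\beta(U)+2\pi\chi(Y)\bigr).$$

A component of $Y$ that misses $\partial U$ is a graph with all degrees at least two, so it has $\chi\le0$. There are at most $m$ other components. Each is a connected subcomplex of a surface with boundary, so it has $\chi\le1$. Thus $\chi(Y)\le m$, which proves the first inequality. For closed $M$, Gauss–Bonnet gives $\beta(M)=\int K_-$, and (1) follows. ∎

### Proof of Theorem 3(a)

For $n=1$ we have $L(u)=2\pi>6$. Let $n\ge2$, so that $k^2=n(n+1)\ge6$.

For a smooth $D\subset S^2$ with $\lambda_1(D)=k^2$, inequality (3) reads $V'(t)+\int_0^tV\le|\partial D|+\beta t$. For $t\le\min(R,t_0)$ it follows that
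$$V(t)=\int_0^t\cos(t-r)\Bigl(V'(r)+\int_0^rV\Bigr)dr\le|\partial D|\sin t+\beta(1-\cos t).$$
The right side is nondecreasing on $[0,t_0]$. When $\beta<0$ this follows from (6), because $k\tan(\pi/2k)<2$ for all real $k\ge\sqrt6$.

Apply Lemma 4, pass to nodal domains by approximation, and sum. Since $\sum\beta(D)=2\pi\chi(Z)\le0$,
$$4\pi\le4L(u)\int_0^{t_0}\cos^2(kt)\cos t\,dt=2L(u)\,\frac{\sin t_0}{1-1/(4k^2)}.$$
Using $x/\sin x\ge1+x^2/6$ and $k^2\ge6$, we conclude that
$$L(u)\ge4k\Bigl(1-\frac1{4k^2}\Bigr)\Bigl(1+\frac{\pi^2}{24k^2}\Bigr)\ge4k\Bigl(1+\frac1{8k^2}\Bigr)>4\sqrt{k^2+\tfrac14}=4n+2.\qquad∎$$

## 4. The exact identity

Write $s=\sin\theta$, $c=\cos\theta$, $f=\log\rho$, $v=|u|$ and $p=|\nabla u|$. On the dense open set $M'=\{vp\ne0\}$, let $\nu=\nabla v/p$ and $e=J\nu$, where $J$ is a local rotation by $\pi/2$. Define $\kappa$, $\tau$ and $B$ by
$$\nabla_e\nu=\kappa e,\qquad\nabla_\nu\nu=\tau e,\qquad B=\kappa\nu-\tau e.$$
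The field $B$ does not depend on the orientation. Its flux form is the connection form $\langle\nabla\nu,e\rangle$. Hence
$$\operatorname{div}\nu=B\cdot\nu=\kappa,\qquad|\nabla\nu|=|B|,\qquad\operatorname{div}B=-K.\tag{7}$$

By the equation, the Hessian of $v$ has entries
$$v_{ee}=p\kappa,\qquad v_{\nu e}=p\tau,\qquad v_{\nu\nu}=-k^2v-p\kappa.\tag{8}$$
Thus $\nabla\log p=-B-k(c/s)\nu$, while $\nabla\log v=k(s/c)\nu$. Differentiating $\tan\theta=p/(kv)$ and $\rho=p/s$ gives
$$\nabla\theta=-k\nu-scB,\qquad\nabla f=-s^2B.\tag{9}$$

### Proof of Theorem 2

Let $X=-k\theta\nu-G(\theta)B$. Since $G'=\theta-sc$, equations (7) and (9) give
$$\operatorname{div}X=k^2+k\kappa(sc-\theta+G')+G'sc|B|^2+GK=k^2+w|\nabla f|^2+GK.\tag{10}$$
We can also write
$$X=-k\,\frac\theta s\,\frac{\nabla v}\rho+\frac12\Bigl(\frac{\theta^2}{s^2}-1\Bigr)\nabla f.\tag{11}$$
Near $\theta=0$, the ratio $\theta/s$ is a smooth function of $s^2=p^2/\rho^2$. So $X$ is smooth on all of $M\setminus Z$, and (10) holds there by continuity.

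Along $Z\setminus S$, the first term of (11) has outward flux density $k\pi/2$ from each side. The second term is continuous across $Z\setminus S$, so its two fluxes cancel.

At distance $r$ from a singular point of order $\ell$, the local expansion of $u$ gives
$$c=O(r),\qquad\nabla f=\frac{\ell-1}r\,\partial_r+O(1).\tag{12}$$
Hence $w|\nabla f|^2=O(1/r)$ is integrable, and $X=\gamma(\ell-1)r^{-1}\partial_r+O(1)$.

Apply the divergence theorem on each nodal domain, with small discs about $S$ removed. Summing and shrinking the discs gives
$$\int_{M\setminus Z}\operatorname{div}X=\pi kL(u)-2\pi\gamma\sum_{x\in S}(\operatorname{ord}_xu-1).$$
This is (2).

Suppose $K\ge0$ and $L(u)=k|M|/\pi$. Since $G$ and $w$ are positive on $M'$, we get $K\equiv0$, and $B=0$ on $M'$. On a small disc in $M'$ the field $\nu$ is then parallel, so $u$ is a plane wave there. By analyticity, its lift to $\mathbb R^2$ is a plane wave. Conversely, a plane wave has constant $\rho>0$, so (2) gives equality. ∎

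*Remark.* Integrating (10) for the ground state of a smooth domain $D$ gives
$$k^2|D|\le\frac\pi2k|\partial D|-2\pi\gamma\chi(D)+\int_D(\gamma-G)K.$$
This yields a second proof of Proposition 5, and hence of Theorem 1, that does not use (3).

## 5. The logarithmic term on the sphere

From now on $M=S^2$ and $k^2=n(n+1)$. By (2),
$$L(u)\ge4k+\frac{E(u)}{\pi k},\qquad 4k=4n+2+O(1/n).\tag{13}$$
We first compute the zonal length. We then show that each peak of $\rho$ contributes to $E$, and that $E=O(\log k)$ forces two peaks of almost maximal height.

### 5.1. The zonal harmonic

Put $n'=n+\frac12$ and $\phi_i=(i-\frac14)\pi/n'$. Let $\vartheta_1<\dots<\vartheta_n$ be the colatitudes of the nodal circles, and let $j_i$ be the positive zeros of $J_0$.

By [16, Theorem 6.3.4], $\vartheta_i=j_i/n'+O(n^{-2})$ uniformly for $i\le(n+1)/2$. McMahon's expansion of $j_i$ then gives
$$\vartheta_i=\phi_i+\frac1{8\pi n'i}+O\Bigl(\frac1{ni^2}+\frac1{n^2}\Bigr).$$
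Both families $(\vartheta_i)$ and $(\phi_i)$ are symmetric about $\pi/2$, and $\sum_{i=1}^n\sin\phi_i=1/(2\sin(\pi/4n'))$. Therefore
$$L(\text{zonal})=2\pi\sum_{i=1}^n\sin\vartheta_i=4n'+\frac1{2n'}\sum_{i\le n/2}\frac{\cos\phi_i}i+O\Bigl(\frac1n\Bigr)=4n+2+\frac{\log n}{2n}+O\Bigl(\frac1n\Bigr).\tag{14}$$

### 5.2. Averaging over the phase

The weight $w$ oscillates and vanishes on $Z$. Against slowly varying fields, however, $E$ acts like $\frac12\int|\nabla f|^2$.

**Lemma 6.** *For each $\varepsilon>0$ there are $\eta,C>0$, independent of $u$ and $n$, such that every smooth vector field $\Phi$ with $|\Phi|\le\eta k$ satisfies*
$$\int\nabla f\cdot\Phi\le(1+\varepsilon)E(u)+\Bigl(\frac12+\varepsilon\Bigr)\int|\Phi|^2+\frac C{k^2}\int|\nabla\Phi|^2+C.$$

*Proof.* Let $\langle\cdot\rangle$ denote the mean over $\theta\in[0,\pi/2]$. Integration by parts gives $\langle w\rangle=\frac12$ and $\langle ws^4\rangle=\frac18$. So the functions $a_1=4ws^2$ and $a_2=2w$ satisfy
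$$\langle(1-a_1)s^2\rangle=0,\qquad\langle1-a_2\rangle=0,\qquad\langle a_i^2/w\rangle=2.$$
Perturb them slightly in $L^2(d\theta/w)$ to smooth functions, still called $a_i$, that equal $1$ near $0$ and vanish near $\pi/2$. We can do this while keeping the first two equalities and ensuring $\langle a_i^2/w\rangle<2+\varepsilon$.

Since $1/w(0)=3/2<2$, there are smooth functions $A_i\ge a_i^2/w$ with $\langle A_i\rangle=2+\varepsilon$ and $A_i=2+\varepsilon$ near $0$. Set
$$g_1=\int_0^\theta(1-a_1)s^2,\qquad g_2=\int_0^\theta(1-a_2),\qquad F_i=\int_0^\theta(A_i-2-\varepsilon).$$
These four functions vanish on some interval $[0,\theta_0]$. They also vanish at $\pi/2$, so they are $O(c)$.

Let $\mathcal E=w|\nabla f|^2$. Where $\theta\ge\theta_0$, we have $c|B|^2\le C\mathcal E$ and $c|B|\le C\sqrt{\mathcal E}$. Let $f_1,f_2$ and $\Phi_1,\Phi_2$ be the components of $\nabla f$ and $\Phi$ in the frame $(\nu,e)$. Then $f_1=-s^2\kappa$ and $|\nabla\Phi_i|\le|\nabla\Phi|+|\Phi||B|$. From (7), (9) and $\operatorname{div}J\nabla f=0$ we obtain
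$$\begin{aligned}
\operatorname{div}(g_1\Phi_1B)&=k(1-a_1)f_1\Phi_1+O(\mathcal R),\\
\operatorname{div}(g_2\Phi_2J\nabla f)&=k(1-a_2)f_2\Phi_2+O(\mathcal R),\\
\operatorname{div}(F_i\Phi_i^2\nu)&=-k(A_i-2-\varepsilon)\Phi_i^2+O(\mathcal R).
\end{aligned}$$
The implied constants depend only on $\varepsilon$, and
$$\mathcal R=|\Phi|\bigl(\mathcal E+|\Phi|\sqrt{\mathcal E}+1\bigr)+|\nabla\Phi|\bigl(\sqrt{\mathcal E}+|\Phi|\bigr).$$

The fields on the left vanish near the critical points of $u$ outside $Z$. They are smooth up to $Z\setminus S$ from each side and vanish there. By (12), they are bounded near $S$. Their divergences therefore integrate to zero.

Using $a_if_i\Phi_i\le wf_i^2+A_i\Phi_i^2/4$, we find
$$\int\nabla f\cdot\Phi=\sum_i\int a_if_i\Phi_i+O\Bigl(\frac1k\int\mathcal R\Bigr)\le E(u)+\frac{2+\varepsilon}4\int|\Phi|^2+O\Bigl(\frac1k\int\mathcal R\Bigr).$$
Finally, $|\Phi|\le\eta k$ implies
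$$\mathcal R/k\le3\eta(\mathcal E+|\Phi|^2+1)+\eta^{-1}k^{-2}|\nabla\Phi|^2.$$
Choose $\eta$ small. ∎

**Lemma 7.** *Fix $N\ge1$, $\alpha>0$ and a smooth probability density $\omega$. Consider a sequence of harmonics with $k\to\infty$. Suppose each has points $x_1,\dots,x_N$, with mutual distances bounded below uniformly, such that*
$$f(x_j)\ge\int f\omega+\alpha\log k-O(1).$$
*Then $\liminf E(u)/\log k\ge\pi N\alpha^2$.*

*Proof.* Fix $\varepsilon>0$, and let $r=\Lambda/k$ with $\Lambda$ large and fixed. Let $\mu_j\le Cr^{-2}$ be a smooth radial probability density supported in the ball of radius $r$ about $x_j$.

By (4), the function $\log q+k^2\operatorname{dist}(\cdot,x_j)^2$ is subharmonic in that ball. This remains true across $S$, where it tends to $-\infty$. Since $q\le\rho^2\le2q$, the mean value inequality gives $\int f\mu_j\ge f(x_j)-O(1)$.

Solve $-\Delta\psi=\sum_j(\mu_j-\omega)$. Then
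$$\int\nabla f\cdot\nabla\psi\ge N\alpha\log k-O(1).$$
The Green function of $S^2$ is $-\frac1{2\pi}\log\operatorname{dist}+O(1)$, with gradient $O(1/\operatorname{dist})$. Together with Bochner's formula, this gives
$$|\nabla\psi|\le\frac Cr,\qquad\int|\nabla\psi|^2=\frac N{2\pi}\log k+O(1),\qquad\int|\nabla^2\psi|^2\le\int(\Delta\psi)^2\le\frac C{r^2},$$
with $C$ independent of $\Lambda$.

For large $\Lambda$, Lemma 6 applies to $\Phi=2\pi\alpha\nabla\psi$ and yields
$$2\pi N\alpha^2\log k\le(1+\varepsilon)E(u)+(1+2\varepsilon)\pi N\alpha^2\log k+O(1).$$
Let $k\to\infty$ and then $\varepsilon\to0$. ∎

Now put $P=\rho^2$ and $Q=\max P$. Normalize $u$ so that $\int P=2k^2\int u^2=1$.

**Lemma 8.** *There is an absolute constant $C$ such that $\int|\nabla P|^2\le CQ^2(E(u)+1)$.*

*Proof.* The function $P=(\frac12\Delta+2k^2)u^2$ is a sum of harmonics of degree at most $2n$. Bernstein's inequality and Bochner's formula give
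$$|\nabla P|\le2kQ,\qquad\int|\nabla^2P|^2\le4k^2\int|\nabla P|^2.$$
Let $I=Q^{-2}\int|\nabla P|^2$ and $\Phi=tQ^{-2}P\nabla P$, with $t>0$. Then
$$|\Phi|\le2tk,\qquad\int\nabla f\cdot\Phi=\frac{tI}2,\qquad\int|\Phi|^2\le t^2I,\qquad\int|\nabla\Phi|^2\le16t^2k^2I.$$
For small $t$, Lemma 6 with $\varepsilon=1$ gives $tI/2\le2E(u)+Ct^2I+C$. Fix $t$ small enough to absorb the term $Ct^2I$. ∎

### 5.3. Short nodal sets force focusing

**Proposition 9.** *If $E(u)=O(\log k)$ along a sequence with $k\to\infty$, then $Q\ge k^{1-o(1)}$.*

*Proof.* Suppose that $Q\le k^{1-2\delta}$ along a subsequence, for some $\delta\in(0,\frac12)$. We associate with $u$ a convex body, show that it is close to a segment, and deduce that $\rho$ has too many peaks.

**Step 1: a tensor with small total determinant.** Let $g$ be the round metric, and set
$$T_0=du\otimes du-u\nabla^2u,\qquad T=T_0+\tfrac12u^2g.$$
Since $\operatorname{div}\nabla^2u=d\Delta u+du$, we have $\operatorname{div}T=0$. The trace $\sigma=\operatorname{tr}T=P+u^2$ is even and satisfies $P\le\sigma\le2P$. Also $T_0=2\,du\otimes du-\frac12\nabla^2(u^2)$, so
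$$T\ge-\tfrac12\nabla^2(u^2).\tag{15}$$

On $M'$, equations (7)–(9) give
$$\det T_0=-\frac{P^2}{k^2}\bigl(k\,sc\,\kappa+s^2c^2|B|^2\bigr),\qquad\Delta f=2\bigl(k\,sc\,\kappa+s^2c^2|B|^2\bigr)+s^2.$$
Since $f=\frac12\log P$, it follows that
$$4k^2\det T_0=|\nabla P|^2-P\Delta P+2P|\nabla u|^2.$$
This holds on all of $S^2$ by continuity. Integrating, and using Lemma 8 and $\int P^2\le Q$, we get
$$\int\det T=\frac1{2k^2}\int\bigl(|\nabla P|^2+P^2\bigr)+\frac14\int u^4\le C\bigl(k^{-4\delta}\log k+k^{-1}\bigr)\le Ck^{-\delta}.\tag{16}$$

**Step 2: the convex body.** For a smooth function $h$, the tensor $T[h]=(\Delta h+h)g-\nabla^2h$ is divergence-free. It is the cofactor tensor of $\nabla^2h+hg$, and
$$\mathcal A(h):=\int\det T[h]=\frac12\int h(\Delta+2)h.$$
When $T[h]$ is positive definite, $h$ is the support function of a convex body in $\mathbb R^3$ with surface area $\mathcal A(h)$.

Since $\sigma$ is even, the equation $(\Delta+2)h=\sigma$ has an even solution, and $\frac12\le\int h\le1$. The tensor $T-T[h]$ is trace-free and divergence-free. It vanishes, because $S^2$ carries no nonzero holomorphic quadratic differential. Thus $T=T[h]$.

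Let $t=k^{\delta-1}$ and $h_t=e^{t\Delta}h$. The operator $e^{t\Delta}$ is an average of rotations, taken against the heat kernel of $SO(3)$. So (15) and the standard heat kernel bound give
$$T[h_t]\ge-\tfrac12\nabla^2e^{t\Delta}(u^2)\ge-Ct^{-2}\|u^2\|_1\,g\ge-Ck^{-2\delta}g.$$
For a suitable constant $C'$, the function $\tilde h=h_t+C'k^{-2\delta}$ is therefore the support function of a centrally symmetric convex body $\mathcal K$.

Let $\sigma_l$ be the component of $\sigma$ of degree $l$. Then
$$\mathcal A(h_t)-\mathcal A(h)=\frac12\sum_{l\ge2}\frac{1-e^{-2tl(l+1)}}{l(l+1)-2}\|\sigma_l\|_2^2\le\frac32t\|\sigma\|_2^2\le6tQ\le6k^{-\delta}.$$
Adding the constant $C'k^{-2\delta}$ changes $\mathcal A$ by $O(k^{-2\delta})$. By (16), $\mathcal K$ has surface area $O(k^{-\delta})$.

**Step 3: concentration along a great circle.** Let $\pm y$ be points of $\mathcal K$ farthest from the origin. Then $|y|=\max\tilde h\ge1/(8\pi)$. Rotate $u$ so that $y$ is vertical.

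A point of $\mathcal K$ at distance $a$ from the vertical axis spans, with $\pm y$, a triangle of area $a|y|$ inside $\mathcal K$. This area is at most the surface area of $\mathcal K$. Hence $\mathcal K$ lies within $O(k^{-\delta})$ of the segment $[-y,y]$, and
$$h_t(x)=|y\cdot x|+O(k^{-\delta})$$
uniformly in $x$.

The distribution $(\Delta+2)|y\cdot x|$ is $2|y|$ times arclength on the equator. For each fixed smooth $\varphi$, it follows that
$$\int\sigma\varphi=\int h_t(\Delta+2)\varphi+O(t)=2|y|\int_{\text{equator}}\varphi+O(k^{-\delta}).\tag{17}$$

Take a smooth probability density $\omega$ supported away from the equator. By (17) and Jensen's inequality,
$$\int f\omega\le\frac12\log\int P\omega\le-\frac\delta2\log k+O(1).$$
Next fix any $N$, and fix $N$ disjoint closed caps centred on the equator. Applying (17) to a bump function in each cap produces points $x_j$ with $f(x_j)\ge-O(1)$.

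Lemma 7 with $\alpha=\delta/2$ now gives $\liminf E(u)/\log k\ge\pi N\delta^2/4$. Since $N$ is arbitrary, this contradicts $E(u)=O(\log k)$. ∎

### 5.4. Proof of Theorem 3(b) and (c)

Suppose $L(u_n)\le4n+2+O(n^{-1}\log n)$. By (13), $E(u_n)=O(\log k)$, so Proposition 9 gives $Q\ge k^{1-o(1)}$. By Bernstein's inequality and our normalization,
$$Q\le2k^2\|u_n\|_\infty^2=\|u_n\|_\infty^2/\|u_n\|_2^2.$$
This proves (c).

Since $P$ is even, it attains its maximum at two antipodal points. At both points $f\ge(\frac12-o(1))\log k$. For the uniform density $\omega$, Jensen's inequality gives $\int f\omega\le0$. Lemma 7, with $N=2$ and $\alpha\uparrow\frac12$, yields
$$E(u_n)\ge\Bigl(\frac\pi2-o(1)\Bigr)\log k.$$
By (13),
$$L(u_n)\ge4n+2+\Bigl(\frac12-o(1)\Bigr)\frac{\log n}n.$$
By (14), this argument applies to harmonics whose nodal length is within $1/n$ of the infimum. Equation (14) also gives the matching upper bound. This proves (b). ∎
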